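\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\BB}{{\mathfrak B}}
\newcommand{\bb}{{\mathfrak b}}
\newcommand{\g}{{\mathfrak g}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\e}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rema}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Non-uniform hyperbolicity for symplectic cocycles]{Density of non-uniform hyperbolicity for smooth symplectic cocycles}
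\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a Lipschitz homeomorphism and an invariant measure which is not concentrated on periodic points. We show that $Sp(2d,\RR)$-cocycles with no zero Lyapunov exponent are dense in the H\"older and $C^r$ classes, $r\le\infty$. Nothing is assumed about the entropy, dimension or recurrence of the base. If the map is only assumed to be non-periodic on the support of the measure, we obtain two positive exponents for $d\ge2$, and we show that three cannot be obtained in general. The theorem of D.~Xu \cite{Xu} gives one.
\end{abstract}

\maketitle

\section{Introduction and main result}

Throughout the paper $f$ is a homeomorphism of a compact metric space $X$ and $\mu$ is an $f$-invariant Borel probability measure. Let $J=\left(\begin{smallmatrix}0&I_d\\-I_d&0\end{smallmatrix}\right)$, and let $Sp(2d,\RR)$ and $Sp(2d,\CC)$ be the groups preserving $\omega(u,v)=u^TJv$. A continuous map $A$ from $X$ to one of these groups defines a cocycle over $f$, with iterates
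$$A^n(x)=A(f^{n-1}x)\cdots A(x),\qquad A^{-n}(x)=A^n(f^{-n}x)^{-1}\qquad(n\ge0).$$
If $\sigma_j$ denotes the $j$-th singular value, the Lyapunov exponents and their partial sums are
$$L_j(A)=\lim_{n\to\infty}\frac1n\int\ln\sigma_j(A^n(x))\,d\mu(x),\qquad L^j=L_1+\dots+L_j .$$
We have $L_1\ge\dots\ge L_d\ge0$ and $L_{2d+1-j}=-L_j$. Thus $L_d(A)>0$ says that no exponent vanishes. For ergodic $\mu$ this is non-uniform hyperbolicity.

We fix $(f,\mu)$ and ask how many exponents can be made positive by a small perturbation of $A$ in a given regularity class. Much is known when the base is random or hyperbolic. Zariski dense random products have simple spectrum \cite{GM}, and so do typical fiber bunched cocycles over hyperbolic systems \cite{BV}. Without bunching, the top exponent is typically positive over hyperbolic measures with local product structure \cite{V,BBCMVX}. Over quasiperiodic bases there are lower bounds for the non-negative exponents at large coupling \cite{DK}.

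For a general base, A.~Avila \cite{Av} proved that $L_1>0$ is dense in every ample class of $SL(2,\RR)$-cocycles, provided that $f$ is not periodic on $\supp\mu$ (no iterate of $f$ is the identity there). D.~Xu \cite[Theorem 1]{Xu} proved the same for $Sp(2d,\RR)$. His theorem says nothing about $L_2,\dots,L_d$. He asked whether simple spectrum is dense, and pointed out the obstacle: Kotani theory gives little information when only some of the exponents vanish.

\subsection{Main results for symplectic cocycles}
Write $\g=\mathfrak{sp}(2d,\RR)$ and $R_z=e^{zJ}$. Following \cite{Av,Xu}, a topological space $\BB$ continuously included in $C(X,Sp(2d,\RR))$ is \emph{ample} if there is a dense subspace $\bb\subset C(X,\g)$, with a finer vector space topology, such that $b\mapsto e^bA$ is a continuous map $\bb\to\BB$ for each $A\in\BB$.

\begin{definition}
An ample space $\BB$ is \emph{standard} if $(\theta,b)\mapsto R_\theta e^bA$ is a continuous map $\RR\times\bb\to\BB$ for each $A\in\BB$.

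A standard space \emph{has cut-offs} if its elements are H\"older continuous and there are continuous functions $\varphi_{p,r}:X\to[0,1]$, for $p\in X$ and $0<r\le\frac12$, such that:
\begin{enumerate}
\item $\varphi_{p,r}(x)=1$ if $\dist(x,p)\le r$, and $\varphi_{p,r}(x)=0$ if $\dist(x,p)\ge2r$;
\item for each neighborhood $U$ of $0$ in $\bb$ there is $m\ge1$ such that $s\varphi_{p,r}B\in U$ whenever $|s|\le r^m$, $B\in\g$ and $\norm B\le1$.
\end{enumerate}
\end{definition}

\begin{rema}
All the usual classes, including the analytic ones, are standard. The H\"older classes on a compact metric space have cut-offs. So do the classes $C^r$, $0<r\le\infty$, on a compact manifold.
\end{rema}

\begin{thm}\label{main}
Let $\BB$ have cut-offs. Assume one of the following:
\begin{enumerate}
\item[(a)] $f$ is Lipschitz on $\supp\mu$, and the periodic points of $f$ do not have full measure;
\item[(b)] $\mu$ is ergodic, and the least number of $r$-balls needed to cover $\supp\mu$ is not $O(\ln\frac1r)$ as $r\to0$.
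\end{enumerate}
Then $\{A:L_d(A)>0\}$ is dense in $\BB$.
\end{thm}

Case (a) covers every non-atomic ergodic measure of every $C^1$ diffeomorphism of a compact manifold, and of every subshift with its usual metric. Case (b) needs no regularity of $f$.

The hypothesis of Avila and Xu also allows measures carried by periodic orbits of unbounded period. Under that hypothesis, the number of exponents that can always be made positive is exactly two.

\begin{thm}\label{two}
Let $d\ge2$ and let $\BB$ have cut-offs. If $f$ is Lipschitz and not periodic on $\supp\mu$, then $\{A:L_2(A)>0\}$ is dense in $\BB$.
\end{thm}

\begin{thm}\label{three}
Let $d\ge3$, $0<\alpha\le1$, and let $f$ be the shift on $X=\{0,1\}^\ZZ$. There is an invariant measure $\mu$, with $f$ not periodic on $\supp\mu$, such that $L_3=0$ on a non-empty open subset of $C^\alpha(X,Sp(2d,\RR))$.
\end{thm}

So for $d\ge3$ neither $L_d>0$ nor simplicity of the spectrum is dense in the full generality of \cite{Xu}.

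One part of the proof of Theorem \ref{main} works in all standard spaces. Its case $h=0$ reproves Xu's theorem for these spaces and non-atomic ergodic measures.

\begin{thm}\label{dom}
Let $\BB$ be standard and let $\mu$ be ergodic and non-atomic. Let $A\in\BB$ have exactly $h<d$ positive exponents. If $h=0$, or if $A$ has a dominated splitting of index $h$ over $\supp\mu$, then $A$ lies in the closure of $\{L_{h+1}>0\}$.
\end{thm}

We do not know whether the conclusion of Theorem \ref{main} holds for every ample space and every non-atomic ergodic measure. In particular, in the analytic and Gevrey classes we prove only Theorem \ref{dom} and Proposition \ref{periodic} below.

\subsection{Main difficulty of the proof, novelty of the paper and some remarks}
The proofs in \cite{Av,Xu} use an average of $L^d$ which is analytic in the perturbation. We know no such expression for $L_d$. Nor can one simply apply Xu's theorem to the bundle of zero exponents. That bundle is only measurable, and the positive exponents may drop under perturbation.

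Suppose that $L_d=0$ on an open set, and take $A$ in it with the largest number $h$ of positive exponents. We argue in three steps.

First, the real part of the Green matrix of $R_\theta A$ vanishes on the bundle of zero exponents (Theorem \ref{kotani}). Kotani and Simon \cite{KS} obtained such reflectionless properties on the strip when all exponents vanish. Ge, Jitomirskaya and You \cite{GJY} treated partially hyperbolic cocycles with two-dimensional center. We need the statement without domination, so we include a proof. It combines an estimate in the style of \cite{KS} with the weak convergence idea of Breimesser and Pearson \cite{BP}.

Second, we replace the measurable center bundle by a holomorphic frame made of minors of long transfer matrices. In this frame the Schwarz reflection principle holds up to an exponentially small error. It follows that a typical orbit cannot, at time $N$, be much more than exponentially far from its own past (Proposition \ref{isolated}). This is the main new step. It is a quantitative relative of Remling's Oracle Theorem \cite{R}. The exact reflection principle was used for $m$-functions in \cite{AJ}.

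Third, these exponentially small distances are summable, so the first $N$ points of a typical orbit are exponentially dense in $\supp\mu$. For Lipschitz $f$ this forces a dominated splitting, a phenomenon akin to the uniformity of cocycles over strongly recurrent subshifts \cite{DL}. Here we use the criterion of Bochi and Gourmelon \cite{BG}. In the dominated case the reflection principle is exact, and we again reach a contradiction.

\subsection{The structure of the paper}
Section \ref{s:green} introduces the Green matrix, and Section \ref{s:kotani} contains the Kotani theoretic identity. Section \ref{s:tools} gives an upper and a lower bound for the effect of a distant perturbation, and Section \ref{s:neutral} compares them. Theorems \ref{main} and \ref{dom} are proved in Section \ref{s:proof}. Section \ref{s:rest} treats periodic orbits and proves Theorems \ref{two} and \ref{three}.

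\section{Complexification and the Green matrix}\label{s:green}

Let $A\in C(X,Sp(2d,\RR))$ and $A_z=R_zA$. We always write $z=\theta+it$, and $t_*=\min\{t,1\}$. In this section $c,C>0$ depend only on $d$ and on an upper bound for $\norm A_\infty$.

\subsection{The invariant splitting}
Let $H_\pm=\ker(iJ\mp I)$, and let $v=v_++v_-$ be the corresponding orthogonal decomposition of $v\in\CC^{2d}$. The Hermitian form
$$Q(v)=v^*(iJ)v=|v_+|^2-|v_-|^2$$
is preserved by $Sp(2d,\RR)$, and $Q(\bar v)=-Q(v)$. The matrix $R_z$ acts as $e^{\mp iz}$ on $H_\pm$. Hence for $t\ge0$
\begin{equation}\label{mono}
Q(A_zv)\ge Q(v)+ct_*|v|^2,\qquad Q(A_zv)\ge e^{\pm2t}Q(v).
\end{equation}

We recall some standard facts, see \cite[Sections 2--4]{Xu}. Each function $z\mapsto L^j(A_z)$ is subharmonic on $\CC$. For $t>0$ the cocycle $A_z$ is uniformly hyperbolic. Its unstable and stable bundles $E^+_z(x)$ and $E^-_z(x)$ are Lagrangian, and $Q$ is positive definite on the first and negative definite on the second. They depend holomorphically on $z$, and on the cocycle in the uniform topology.

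The Lagrangian subspaces on which $Q\le0$ are the graphs of the symmetric contractions $H_-\to H_+$. They form a compact convex set $\overline{SD_d}$, the closed Siegel disc. For $t\ge0$ this set is mapped into itself by $A_z(x)^{-1}$, and
\begin{equation}\label{limit}
A_z^n(x)^{-1}Y\to E_z^-(x)\quad\text{as } n\to\infty,\qquad t>0,\ Y\in\overline{SD_d}.
\end{equation}

\subsection{The Green matrix}
For $t>0$ let $P^\pm$ be the projections of the splitting $E^+_z(x)\oplus E^-_z(x)$, and put
$$G(z,x)=J(P^--P^+).$$
This matrix is symmetric, because both subspaces are Lagrangian. For $v\in\CC^{2d}$ put
\begin{equation}\label{psi}
\psi_j=\begin{cases}A_z^j(x)P^-v,&j\ge0,\\ A_z^j(x)P^+v,&j<0,\end{cases}\qquad \zeta_j=A(f^jx)\psi_j .
\end{equation}

\begin{lemma}\label{green}
Let $t>0$ and $N\ge0$. Let $\tilde G$ be the Green matrix of $e^bA$, where $b\in C(X,\g)$ and $\norm b_\infty\le1$.
\begin{enumerate}
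\item $\Im G\ge0$, $\norm G\le Ct_*^{-1}$, and $\sum_{j\notin[-N,N)}|\psi_j|^2\le Ct_*^{-2}e^{-2tN}|v|^2$.
\item $\norm{\tilde G-G}\le Ct_*^{-2}\big(\max_{j\in[-N,N)}\norm{b(f^jx)}+e^{-2tN}\norm b_\infty\big)$.
\item For fixed $z$ we have $\tilde G-G=\dot G[b]+O(\norm b_\infty^2)$ uniformly in $x$. Here $\dot G$ is bounded and linear in $b$, and
$$v^T\dot G[b]v=-2\sum_{j\in\ZZ}\omega\big(\zeta_j,b(f^jx)\zeta_j\big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Expanding $v=P^+v+P^-v$ gives $\Im(v^*Gv)=Q(P^+v)-Q(P^-v)$. We sum the first inequality of \eqref{mono} along the two decaying orbits, and then apply the second:
\begin{align*}
ct_*\sum_{j\notin[-N,N)}|\psi_j|^2&\le Q(A_z^{-N}(x)P^+v)-Q(A_z^N(x)P^-v)\\
&\le e^{-2tN}\Im(v^*Gv).
\end{align*}
Since $|Gv|\le|v|+2|\psi_0|$, the case $N=0$ gives $|\psi_0|\le Ct_*^{-1}|v|$, and (1) follows.

Let $\tilde P^\pm$ and $\tilde\psi_j$ be defined by $e^bA$ and a vector $w$. Summing the increments of $\omega(\psi_j,\tilde\psi_j)$ on each half-line, we get
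\begin{align*}
\sum_{j\in\ZZ}\omega\big(\zeta_j,(e^{b(f^jx)}-I)A(f^jx)\tilde\psi_j\big)
&=\omega(P^+v,\tilde P^+w)-\omega(P^-v,\tilde P^-w)\\
&=\omega\big(v,(\tilde P^+-P^+)w\big)=-\tfrac12v^T(\tilde G-G)w .
\end{align*}
Now (2) follows from (1) and the Cauchy--Schwarz inequality. The expansion in (3) holds by holomorphic dependence on the cocycle, and the last identity determines its linear term.
\end{proof}

For real $a$, the function $g=a^TG(\cdot,x)a$ is a Herglotz function. So for every $x$, the matrix $G(\cdot,x)$ has a finite non-tangential limit $G(\theta,x)$ at almost every $\theta\in\RR$. The non-negative harmonic function $\Re\sqrt{-ig}$ dominates $|g/2|^{1/2}$ and is bounded by $C|a|$ at $z=i$. Therefore
\begin{equation}\label{half}
\int_{-1}^1\norm{G(\theta,x)}^{1/2}\,d\theta\le C\qquad\text{for all }x\in X.
\end{equation}

\section{A Kotani theoretic identity}\label{s:kotani}

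\begin{thm}\label{kotani}
Let $\mu$ be ergodic and $A\in C(X,Sp(2d,\RR))$. Let $E^0(\theta,x)\subset\CC^{2d}$ be the Oseledets space of $A_\theta$ for the exponent $0$. For almost every $(\theta,x)\in\RR\times X$:
\begin{enumerate}
\item the matrix $\Re G(\theta,x)$ vanishes on $E^0(\theta,x)$;
\item $\norm{A_\theta^n(x)|_{E^0(\theta,x)}}^2\le2\norm{G(\theta,x)}\,\norm{G(\theta,f^nx)}$ for all $n\in\ZZ$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $k\ge1$, put $h=d-k$, and consider only those $\theta$ for which $\dim E^0=2k$. Write $\CC^{2d}=E^u\oplus E^0\oplus E^s$ according to the sign of the exponents. The boundary values of $P^\pm$ are the projections of a measurable invariant Lagrangian splitting $E^+\oplus E^-$, and $Q\ge0$ on $E^+$.

\smallskip
\emph{Step 1. The space $\Pi=E^+\cap E^0$ has dimension $k$, and $Q$ is positive definite on it.}

Let $\nu$ be the Riesz measure of $L^d(A_z)$. Projecting $\nu$ locally to $\RR$ and differentiating, we see that $\nu\{|z-\theta|<r\}=O(r)$ for almost every $\theta$. For such $\theta$, Jensen's formula shows that the mean of $L^d(A_z)$ on the circle $|z-\theta|=r$ is $L^d(A_\theta)+O(r)$. The mean of $L^h(A_z)$ is at least $L^h(A_\theta)=L^d(A_\theta)$. So the non-negative function
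$$u(z)=L_{h+1}(A_z)+\dots+L_d(A_z)$$
has mean $O(r)$. Hence $u(z_i)=O(\Im z_i)$ along some sequence $z_i$ tending to $\theta$ non-tangentially.

Let $q_1\ge\dots\ge q_d>0$ be the eigenvalues of $Q$ on $E_z^+(x)$, relative to the Euclidean norm. Use $Q$ as a metric on the bundle $E_z^+$. By \eqref{mono}, for $0<t\le1$ the $j$-th smallest singular value of $A_z(x)|_{E_z^+}$ is at least $(1+ct/q_j)^{1/2}$. The product of the $k$ smallest singular values is supermultiplicative. Thus
$$\frac{u(z)}t\ge\frac1{2t}\int\ln\Big(1+\frac{ct}{q_k}\Big)d\mu\ge\frac12\int\frac{c}{q_k+ct}\,d\mu .$$
By Fatou's lemma along $z_i$, the form $Q$ has rank at least $k$ on $E^+(\theta,x)$ for almost every $x$.

The projection $P^+(\theta,\cdot)$ commutes with the cocycle. By recurrence it is bounded along subsequences of almost every forward and backward orbit, so it preserves the Oseledets spaces. The invariant form $Q$ vanishes on $E^u$ and on $E^s$. As $Q\ge0$ on $E^+$, the spaces $E^+\cap E^u$ and $E^+\cap E^s$ lie in the kernel of $Q|_{E^+}$. So $Q$ has rank at least $k$ on $\Pi$. Finally $\dim\Pi\le k$, because $\Pi$ is isotropic in the symplectic space $E^0$.

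\smallskip
\emph{Step 2. We have $E^-=E^s\oplus\overline\Pi$.}

By Step 1, $\CC^{2d}=E^u\oplus\Pi\oplus\overline\Pi\oplus E^s$. Put
$$Y_-=E^s\oplus\overline\Pi\in\overline{SD_d},\qquad Y_+=E^u\oplus\Pi .$$
Fix $\rho>1$, a small $\e>0$ and $Y\in\overline{SD_d}$. Let $S$ be the set of $(\theta,x)$ with $|\theta|\le\rho$ at which the four projections have norm at most $\rho$, $|w|^2\le\rho Q(w)$ on $\Pi$, and $\dist(Y_-,Y)<\e$. Let $S_x=\{\theta:(\theta,x)\in S\}$.

Suppose that $\theta\in S_x\cap S_{f^nx}$ and that $n$ is large in terms of $(\theta,x)$. Since $Q$ is invariant, both $A_\theta^n(x)|_{Y_-}$ and the inverse of $A_\theta^n(x)|_{Y_+}$ have norm at most $C(\rho)$. At $f^nx$, the space $Y$ is the graph of a map $Y_-\to Y_+$ of norm at most $C(\rho)\e$. Pulling back this graph gives
\begin{equation}\label{pull}
\dist\big(A_\theta^n(x)^{-1}Y,\,Y_-(\theta,x)\big)\le C(\rho)\e .
\end{equation}

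The map $x\mapsto1_{S_x}$ is measurable with values in the separable space $L^1(\RR)$. By Poincar\'e recurrence, for almost every $x$ there are $n_i\to\infty$ with $|S_x\triangle S_{f^{n_i}x}|<2^{-i}$. So for almost every $\theta\in S_x$, \eqref{pull} holds with $n=n_i$ for all large $i$.

On the other hand, the maps $z\mapsto A_z^n(x)^{-1}Y\in\overline{SD_d}$ are uniformly bounded holomorphic functions on the upper half-plane. By \eqref{limit}, their boundary values converge to $E^-(\cdot,x)$ in the weak-$*$ topology of $L^\infty(\RR)$. Since balls are convex, $\dist(E^-,Y_-)\le C(\rho)\e$ almost everywhere on $S$. Let $Y$ run over a countable dense set, then let $\e\to0$ and $\rho\to\infty$. This proves Step 2.

\smallskip
\emph{Step 3.} For $w\in\Pi$ we now have $Gw=-Jw$ and $G\bar w=J\bar w$. Hence $(\Re G)w=0$, which gives (1), and $Hw=iJw$ for $H=\Im G\ge0$. It follows that
$$|w|^2=|Hw|^2\le\norm H\,w^*Hw\le\norm G\,Q(w).$$
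Write $v\in E^0$ as $w_1+\bar w_2$ with $w_1,w_2\in\Pi$. Then $v^*Hv=Q(w_1)+Q(w_2)$. Applying the last inequality at $f^nx$, we get
$$|A^n_\theta(x)v|^2\le2\norm{G(\theta,f^nx)}\big(Q(w_1)+Q(w_2)\big),$$
and (2) follows.
\end{proof}

\section{The effect of a distant perturbation}\label{s:tools}

\subsection{An approximate reflection principle}

\begin{lemma}\label{reflection}
There is an absolute constant $\kappa\in(0,1)$ with the following property. Let $0<\eta\le\frac12$ and $D^+=\{|z|<\eta,\ t>0\}$. Let $G(z),\tilde G(z)$ be Green matrices, of norm at most $C_0/t$ on $D^+$. Let $V,\tilde V$ be holomorphic matrices of the same size on $\{|z|<2\eta\}$, with $2d$ rows, real for real $z$, and of norm at most $C_0$. Put $\Gamma=V^TGV$ and $\tilde\Gamma=\tilde V^T\tilde G\tilde V$. Suppose that for some $\e,\sigma\in(0,1]$:
\begin{enumerate}
\item[(i)] $\norm{\tilde\Gamma-\Gamma}\le C_0\e t^{-2}$ on $D^+$;
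\item[(ii)] $\norm{\tilde\Gamma-\Gamma}\le C_0\e\sigma$ on $D^+\cap\{t\ge\eta/4\}$;
\item[(iii)] $\int_{-\eta}^\eta\min\{1,\norm{\Re\Gamma(\theta)}+\norm{\Re\tilde\Gamma(\theta)}\}\,d\theta\le C_0\e\sigma$.
\end{enumerate}
Then $\norm{\tilde\Gamma(z)-\Gamma(z)}\le C\e\sigma^\kappa$ for $z\in D^+$ with $|z|\le\eta/2$. The constant $C$ depends only on $z,\eta,C_0$ and the sizes of the matrices.
\end{lemma}

\begin{proof}
By polarization it suffices to compare $g=a^T\Gamma a$ and $\tilde g=a^T\tilde\Gamma a$ for a real unit vector $a$. Let $v=V(z)a$. Then $\bar v=V(\bar z)a$, so $|v-\bar v|\le Ct$, and $g-v^*Gv=(v-\bar v)^TGv$ is bounded on $D^+$. We can therefore choose $C_1$ such that $g+iC_1$ and $\tilde g+iC_1$ take values in $\{\Im\ge1\}$, where the logarithm is $1$-Lipschitz. On the upper half of the unit disc define
$$F(z)=\frac{\ln(\tilde g(\eta z)+iC_1)-\ln(g(\eta z)+iC_1)}{C_2\e}.$$
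Its imaginary part is bounded. Note that $|\arg(g+iC_1)-\frac\pi2|\le\min\{\frac\pi2,|\Re g|\}$, and likewise for $\tilde g$. So for a suitable $C_2$,
$$|F|\le t^{-2},\qquad |F|\le\sigma\ \text{ for }t\ge\tfrac14,\qquad\int_{-1}^1|\Im F(\theta)|\,d\theta\le\sigma .$$

Put $F_1(z)=\frac1\pi\int_{-1}^1\frac{\Im F(s)}{s-z}ds$, so that $|F_1|\le\sigma/t$. The imaginary part of $F_2=F-F_1$ is bounded and has boundary value $0$ almost everywhere on $(-1,1)$. Hence $F_2$ extends to the unit disc by reflection, and $|F_2|\le2|t|^{-2}$.

On the circle $|z|=\frac34$ we have $|z^2-\frac9{16}|=\frac32|t|$. The maximum principle for $(z^2-\frac9{16})^2F_2$ therefore bounds $F_2$ on $|z|\le\frac23$ by an absolute constant. Also $|F_2|\le5\sigma$ for $t\ge\frac14$. By the two constants theorem, $|F_2|\le C\sigma^\kappa$ on $|z|\le\frac12$, with $C$ and $\kappa$ absolute. Thus $|F|\le C\sigma^\kappa/t$ there. Since $|g|,|\tilde g|\le C/t$, the lemma follows by exponentiating.
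\end{proof}

\subsection{A lower bound}
From here to the end of Section \ref{s:neutral}, $\mu$ is ergodic and $A\in C(X,Sp(2d,\RR))$ has exactly $h<d$ positive exponents. Put $k=d-h$. Put $\lambda=L_h(A)$ if $h\ge1$, and $\lambda=1$ if $h=0$. Fix a basis $\cE$ of $\g$ consisting of matrices of norm $1$.

For $0<\tau<\lambda/2$ let
$$Z_\tau=\{z:\ |z|<\tau,\ t>0,\ |L_j(A_z)-L_j(A)|<\tau\text{ for all }j\}.$$
This set has positive area. Indeed $L^j(A_{\bar z})=L^j(A_z)$, and by upper semicontinuity and the submean inequality, the mean of $|L^j(A_z)-L^j(A)|$ over the disc $|z|<r$ tends to $0$ with $r$. For $z\in Z_\tau$ let $E_z^c$ be the sum of the Oseledets spaces of $A_z$ with exponents in $(-\tau,\tau)$. It has dimension $2k$, and $E_z^c\cap E_z^-$ has dimension $k$.

We use the Oseledets theorem in the following form. Almost every $x$ is \emph{regular} for a given cocycle. This implies that, uniformly for $|i|,|n|=O(N)$, the Oseledets projections at $f^ix$ have norm $e^{o(N)}$, and the $n$-th iterate at $f^ix$ multiplies lengths in the space of exponent $\chi$ by $e^{n\chi+o(N)}$.

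\begin{definition}
Given $x\in X$, a continuous function $\varphi:X\to[0,1]$ \emph{marks the time $N$} if $\varphi(f^Nx)=1$ and $\varphi(f^jx)=0$ for $0\le j<N$. We write $y_N=f^{\lfloor N/2\rfloor}x$.
\end{definition}

Nothing is assumed about $\varphi$ at negative times or after time $N$. The next lemma shows that these other values cannot cancel the effect of the marked time.

\begin{lemma}\label{lower}
Fix $0<\tau<\lambda/2$. Almost every $x$ has the following property. Suppose that $\varphi_N$ marks the time $N$, for $N$ in an infinite set. Then there is $z_0\in Z_\tau$ such that $x$ is regular for $A_{z_0}$ and, for infinitely many of these $N$, there are $B\in\cE$ and a unit vector $v\in E^c_{z_0}(y_N)$ with
$$\big|v^T\dot G[\varphi_NB](z_0,y_N)\,v\big|\ge e^{-\tau N}.$$
\end{lemma}

\begin{proof}
Fix a countable set $Z\subset Z_\tau$ with an accumulation point in the upper half-plane. Let $x$ be regular for $A_z$ for all $z\in Z$. Put $M=N-\lfloor N/2\rfloor$.

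Let $t>0$ and $v\in E_z^-(y_N)$, and define $\psi_j,\zeta_j$ by \eqref{psi} at the point $y_N$. They vanish for $j<0$. By Lemma \ref{green}(3),
$$v^T\dot G[\varphi_NB]v=-2\tr(JB\,\Xi),\qquad \Xi=\sum_{i\ge0}\varphi_N(f^{N+i}x)\,\zeta_{M+i}\zeta_{M+i}^T .$$
The matrices $JB$, $B\in\cE$, form a basis of the symmetric matrices. So it suffices to bound $\norm\Xi$ from below.

The vector $\zeta_M$ ranges over a $Q$-negative Lagrangian, which is a graph over $H_-$. Hence there are linear maps $S_i(z):H_-\to H_-$, holomorphic in $z$, with $(\zeta_{M+i})_-=S_i(z)(\zeta_M)_-$ for all $v$. On $H_-\otimes H_-$ put
$$T_N(z)=\sum_{i\ge0}\varphi_N(f^{N+i}x)\,S_i(z)\otimes S_i(z).$$
By Lemma \ref{green}(1), the $T_N$ are locally uniformly bounded on the upper half-plane. Since $Q(R_z\zeta_j)=Q(\psi_{j+1})\le0$, we have $|R_z\zeta_j|\le\sqrt2e^{-t}|(\zeta_j)_-|$, and so $\norm{S_i}\le(Ce^{-t})^i$. Thus $T_N(z)\to I$ as $t\to\infty$, uniformly in $N$.

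By Montel's theorem, along a subsequence $\det T_N$ converges to a holomorphic function which is not identically zero. Choose $z_0\in Z$ where it does not vanish. Along a tail of the subsequence, $T_N(z_0)^{-1}$ is bounded. Projecting the tensor $\Xi$ to $H_-\otimes H_-$, we get $\norm\Xi\ge c|\psi_M|^2$ at $z_0$, with $c$ independent of $N$.

Finally take a unit vector $v\in E^c_{z_0}\cap E^-_{z_0}$ at $y_N$. By regularity,
$$|\psi_M|^2\ge e^{-NL_{h+1}(A_{z_0})-o(N)},$$
and $L_{h+1}(A_{z_0})<\tau$.
\end{proof}

\section{Perturbations which keep the zero exponents}\label{s:neutral}

Fix $\eta_0>0$. Call $b\in C(X,\g)$ \emph{neutral} if $\norm b_\infty\le1$ and
$$L_{h+1}(R_\theta e^bA)=0\quad\text{for almost every }\theta\in(-\eta_0,\eta_0).$$
In this section $\cF$ is a countable set of neutral perturbations with $0\in\cF$. By Fubini's theorem, almost every $x$ has the following property: for each $b\in\cF$ and each point of the orbit of $x$, the conclusions of Theorem \ref{kotani} hold for $e^bA$ at almost every $\theta\in(-\eta_0,\eta_0)$, with $\dim E^0\ge2k$. We only consider such $x$. From now on $c$ and $C$ may depend on all data except $N$ and the perturbation.

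\subsection{The general case}

\begin{prop}\label{isolated}
Let $h\ge1$. There is $\gamma>0$ such that, for almost every $x$, only finitely many $N$ have the following property: there are a function $\varphi_N$ marking the time $N$ and a number $s_N\in[e^{-\gamma N},2e^{-\gamma N}]$ such that $s_N\varphi_NB\in\cF$ for all $B\in\cE$.
\end{prop}

\begin{proof}
\emph{Step 1. The constants.} Let $\delta=\kappa\lambda/80$. Choose an integer $m$, and then $0<\eta\le\min\{\eta_0,\frac12\}$, such that
\begin{equation}\label{usc}
\frac1m\int\max_{|z|\le2\eta}\ln\norm{\Lambda^jA_z^m}\,d\mu<L^j(A)+\delta\qquad(1\le j\le2d).
\end{equation}
Here $\Lambda^j$ is the $j$-th exterior power. Put
$$\beta=\min\Big\{\frac14,\frac\eta\lambda\Big\},\qquad\gamma=2\delta\beta,\qquad\tau=\min\Big\{\frac\gamma2,\frac\delta d,\frac\eta2\Big\}.$$
Let $x$ satisfy Lemma \ref{lower}, and Birkhoff's theorem for the integrands in \eqref{usc}. Suppose that infinitely many $N$ have the stated property. Take $z_0$, a large $N$, and $B,v$ from Lemma \ref{lower}. Write
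$$y=y_N,\qquad n=\lfloor\beta N\rfloor,\qquad b=s_N\varphi_NB .$$
Let $G,\tilde G$ be the Green matrices of $A$ and $e^bA$ at $y$. By Lemma \ref{green}(3),
\begin{equation}\label{big}
|v^T(\tilde G-G)(z_0)v|\ge s_Ne^{-\tau N}-Cs_N^2\ge\tfrac12e^{-3\gamma N/2}.
\end{equation}
We shall prove a much smaller upper bound.

\smallskip
\emph{Step 2. A holomorphic frame.} Define $W(z):\CC^{2d}\to\CC^{4d}$ by
$$W(z)u=\big(A_z^n(y)u,\,A_z^{-n}(y)u\big).$$
Since $\varphi_N$ marks the time $N$, the cocycle $e^bA$ gives the same matrix $W(z)$.

By subadditivity, \eqref{usc} and Birkhoff's theorem, $\norm{\Lambda^jA_z^{\pm n}(y)}\le e^{n(L^j(A)+\delta)}$ for $|z|\le2\eta$. For the negative iterate we used that a symplectic matrix and its inverse have the same singular values. Now $L^j(A)\le L^h(A)$ for all $j$, and $L^j(A)\le L^h(A)-\lambda$ for $j<h$. Put $\Omega=e^{2n(L^h(A)+\delta)}$. Laplace expansion of the minors of $W$ gives
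\begin{equation}\label{minors}
\norm{\Lambda^{2h}W(z)}\le C\Omega,\qquad\norm{\Lambda^{2h-1}W(z)}\le C\Omega e^{-\lambda n}\qquad(|z|\le2\eta).
\end{equation}
At $z_0$ there is also a lower bound. Restrict $W(z_0)$ to the sum of the spaces of the $h$ largest and the $h$ smallest exponents. Project its first component to the former space and its second component to the latter. Regularity of $x$ gives
\begin{equation}\label{minorlow}
\norm{\Lambda^{2h}W(z_0)}\ge e^{2nL^h(A_{z_0})-o(N)}\ge\Omega e^{-5\delta n}.
\end{equation}

Choose $2h$ rows $w_1(z),\dots,w_{2h}(z)$ of $W(z)$ whose exterior product has maximal norm at $z_0$. Identify $\Lambda^{2d}\CC^{2d}$ with $\CC$, and define $V(z):\Lambda^{2k-1}\CC^{2d}\to\CC^{2d}$ by
$$u^TV(z)\xi=\Omega^{-1}\,w_1(z)\wedge\dots\wedge w_{2h}(z)\wedge\xi\wedge u .$$
This matrix is holomorphic in $z$ and real for real $z$. If the rows are independent, compute in an orthonormal basis adapted to their span. One finds that $V$ is $\Omega^{-1}|w_1\wedge\dots\wedge w_{2h}|$ times a partial isometry onto the common kernel of the rows. In particular
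$$\norm{V(z)}\le C\quad(|z|\le2\eta),\qquad\norm{V(z_0)}\ge ce^{-5\delta n}.$$

\emph{Claim.} Let $|z|\le2\eta$, and let $E$ be a $2k$-dimensional subspace with $\norm{W(z)|_E}\le\rho$. Then $\norm{V(z)-V'}\le C\rho e^{-\lambda n}$, where $V'$ is a scalar multiple of a partial isometry onto $E$.

To see this, let $W'$ be equal to $W(z)$ on the orthogonal complement of $E$ and to $0$ on $E$. Evaluating on exterior products of an orthonormal basis adapted to $E$, we get
$$\norm{\Lambda^{2h}W(z)-\Lambda^{2h}W'}\le C\rho\norm{\Lambda^{2h-1}W(z)}.$$
Define $V'$ from the corresponding rows of $W'$. These rows vanish on $E$, so either $V'=0$ or their common kernel is $E$. The claim now follows from \eqref{minors}.

\smallskip
\emph{Step 3. Reflection.} We apply Lemma \ref{reflection} with $\tilde V=V$, $\e=1$ and $\sigma=e^{-\lambda n/4}$. By Lemma \ref{green}(2), $\norm{\tilde G-G}\le Ct^{-2}e^{-tN}$ on $D^+$. Since $\eta N\ge\lambda n$, this gives (i) and (ii).

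For (iii), let $\Theta(\theta)$ be the largest norm of the Green matrix of $e^bA$ at the points $y,f^ny,f^{-n}y$. For almost every $|\theta|<\eta$, choose a $2k$-dimensional subspace $E$ of the space $E^0(\theta,y)$ of $e^bA$. By Theorem \ref{kotani}, $\Re\tilde G(\theta)$ vanishes on $E$ and $\norm{W(\theta)|_E}\le2\Theta$. The claim gives
$$\norm{\Re\tilde\Gamma(\theta)}=\norm{V^T(\Re\tilde G)(V-V')}\le C\Theta^2e^{-\lambda n}.$$
The same argument applies to $\Gamma$, because $0\in\cF$. Now (iii) follows from \eqref{half} and the inequality $\min\{1,a\}\le a^{1/4}$. We conclude that
\begin{equation}\label{small}
\norm{V^T(\tilde G-G)V}\le Ce^{-\kappa\lambda n/4}=Ce^{-20\delta n}\quad\text{at }z_0 .
\end{equation}

\emph{Step 4. The contradiction.} By regularity, the claim applies at $z_0$ with $E=E^c_{z_0}(y)$ and $\rho=e^{\delta n}$. As $\lambda>80\delta$, we get $\norm{V(z_0)-V'}\le Ce^{-79\delta n}$, and so $\norm{V'}\ge ce^{-5\delta n}$. Hence $v=V'\xi$ with $|\xi|\le Ce^{5\delta n}$, and $|v-V(z_0)\xi|\le Ce^{-74\delta n}$. By \eqref{small},
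$$|v^T(\tilde G-G)(z_0)v|\le Ce^{-10\delta n}\le Ce^{-5\gamma N}.$$
For large $N$ this contradicts \eqref{big}.
\end{proof}

\subsection{The dominated case}
We recall the criterion of Bochi and Gourmelon \cite{BG}. A continuous cocycle has a dominated splitting of index $h$ over a compact invariant set $K$ if and only if there are $c,C>0$ with
\begin{equation}\label{BG}
\sigma_{h+1}(A^n(y))\le Ce^{-cn}\sigma_h(A^n(y))\qquad\text{for all }y\in K,\ n\ge0 .
\end{equation}

\begin{prop}\label{dominated}
Let $\mu$ be non-atomic. Suppose that $h=0$, or that $A$ has a dominated splitting of index $h$ over $\supp\mu$. Then the set
$$\mathcal D=\{b:\ sb\in\cF\text{ for arbitrarily small }s>0\}$$
is not dense in $C(X,\g)$.
\end{prop}

\begin{proof}
Let $h\ge1$. By \eqref{BG} and the symmetry of the singular values, $A$ is also dominated of index $2d-h$. So it has a dominated splitting $E^u\oplus E^c\oplus E^s$ over $\supp\mu$, of dimensions $h,2k,h$. The splitting persists for complex cocycles $A'$ uniformly close to $A$. The projection $P^c(A',y)$ to $E^c$ is bounded and holomorphic in $A'$, and for some $c_0>0$
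\begin{equation}\label{local}
\norm{P^c(A',y)-P^c(A'',y)}\le C\sum_{j\in\ZZ}e^{-c_0|j|}\norm{A'(f^jy)-A''(f^jy)}.
\end{equation}
Indeed, each of $E^u$, $E^u\oplus E^c$, $E^c\oplus E^s$ and $E^s$ is a limit of graph transforms along a half-orbit of $y$. After a fixed number of iterates these are uniform contractions, and they depend holomorphically on the matrices. If $h=0$ we put $P^c=I$.

Choose $0<\eta\le\min\{\eta_0,\frac12\}$ so that this applies near $A_z$ for all $|z|\le2\eta$. Put $a=\min\{1,c_0/2,\eta/4\}$, and fix $0<\tau<\min\{\kappa a,\eta/2,\lambda/2\}$.

Suppose that $\mathcal D$ is dense. A typical $x$ is not periodic, so every time $N$ is marked by some $\varphi_N$. Take $z_0$, a large $N$, and $B,v$ from Lemma \ref{lower}. Choose $b\in\mathcal D$ with $\norm{b-\varphi_NB}_\infty\le e^{-N}$, and a small $s>0$ with $sb\in\cF$. Let $G,\tilde G$ be the Green matrices of $A$ and $e^{sb}A$ at $y_N$, and put
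$$V(z)=P^c(A_z,y_N),\qquad\tilde V(z)=P^c(R_ze^{sb}A,y_N).$$
By \eqref{local} and Lemma \ref{green}(2), on $D^+$ we have
$$\norm{\tilde V-V}\le Cse^{-aN},\qquad\norm{\tilde G-G}\le Cst^{-2}(e^{-N}+e^{-tN}).$$
So (i) and (ii) of Lemma \ref{reflection} hold with $\e=s$ and $\sigma=e^{-aN}$. For almost every $\theta\in(-\eta,\eta)$, the exponents of both cocycles on their center bundles vanish. Hence $\Re\Gamma(\theta)=\Re\tilde\Gamma(\theta)=0$ by Theorem \ref{kotani}, which gives (iii).

Since $V(z_0)v=v$, we obtain $|v^T(\tilde G-G)(z_0)v|\le Cse^{-\kappa aN}$. Divide by $s$ and let $s\to0$. This gives $|v^T\dot G[b]v|\le Ce^{-\kappa aN}$, and therefore
$$|v^T\dot G[\varphi_NB]v|\le Ce^{-\kappa aN}.$$
As $\tau<\kappa a$, this contradicts Lemma \ref{lower} for large $N$.
\end{proof}

\section{The proof of Theorems \ref{main} and \ref{dom}}\label{s:proof}

\begin{lemma}\label{cover}
Let $\mu$ be ergodic, $K=\supp\mu$, and let $x\in K$ have a dense forward orbit in $K$. Suppose that for some $a>0$ and all large $N$,
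\begin{equation}\label{close}
\min_{0\le j<N}\dist(f^Nx,f^jx)\le e^{-aN}.
\end{equation}
\begin{enumerate}
\item For large $N$, every point of $K$ is within $Ce^{-aN}$ of $\{f^jx:0\le j<N\}$.
\item Suppose also that $f$ is Lipschitz on $K$, that $A$ is H\"older and has exactly $h$ positive exponents with $1\le h<d$, and that $x$ is regular for $A$. Then $A$ has a dominated splitting of index $h$ over $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start from $f^ix$ with $i\ge N$, and apply \eqref{close} repeatedly until the time drops below $N$. The times used are distinct, so the total distance is at most $\sum_{l\ge N}e^{-al}$. This proves (1) on the forward orbit, and hence on $K$.

For (2), there are $C_1>1$ and $\alpha>0$ with $\norm{A^n(y)-A^n(y')}\le C_1^n\dist(y,y')^\alpha$ on $K$. Fix an integer $q$ with $qa\alpha>\ln C_1$, and apply (1) with $N=qn$. For large $n$ and every $y\in K$ we find $0\le j<qn$ with $\norm{A^n(y)-A^n(f^jx)}\le1$. By regularity, uniformly in $0\le j<qn$,
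$$\sigma_h(A^n(f^jx))=e^{nL_h(A)+o(n)},\qquad\sigma_{h+1}(A^n(f^jx))=e^{o(n)}.$$
The singular values of $A^n(y)$ differ from these by at most $1$. So \eqref{BG} holds.
\end{proof}

Fix a countable set $\bb_0\subset\bb$ which is dense in $C(X,\g)$.

\begin{proof}[Proof of Theorem \ref{dom}]
Suppose that $L_{h+1}=0$ on a neighborhood of $A$. Choose $\eta_0>0$ and a neighborhood $U\subset\{\norm b_\infty\le1\}$ of $0$ in $\bb$ such that $R_\theta e^bA$ lies in this neighborhood of $A$ for $|\theta|<\eta_0$ and $b\in U$. The set $\cF=U\cap\{sb:s\in\QQ,\ b\in\bb_0\}$ consists of neutral perturbations, and $\mathcal D\supset\bb_0$. This contradicts Proposition \ref{dominated}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $L_d=0$ on a non-empty open set $\cU\subset\BB$. In case (a), replace $\mu$ by its normalized restriction to the non-periodic points. Since $\sigma_d\ge1$, we still have $L_d=0$ on $\cU$. In case (b) the support is infinite, so $\mu$ is non-atomic.

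Let $h<d$ be the largest number of positive exponents of an element of $\cU$, and let $A\in\cU$ attain it. Then $L_{h+1}=0$ on $\cU$. Choose $\eta_0$ and $U$ as in the previous proof, and fix a countable dense set $X_0\subset X$. Let $\cF$ be the set of elements of $U$ of the form $sb$ or $s\varphi_{p,r}B$, where $s,r\in\QQ$, $b\in\bb_0$, $p\in X_0$ and $B\in\cE$.

We reduce to an ergodic measure. Each $L_j$ with $j\le d$ is the average of the corresponding non-negative exponents of the ergodic components. By Fubini's theorem, for almost every component we have $L_{h+1}(A)=0$ and all elements of $\cF$ are neutral. Almost every component is non-atomic and supported in $\supp\mu$. If $h\ge1$, a set of components of positive measure has $L_h(A)>0$. Replace $\mu$ by a component with all these properties. We are now in the setting of Section \ref{s:neutral}.

By Proposition \ref{dominated}, $h\ge1$ and $A$ has no dominated splitting of index $h$ over $\supp\mu$. Take $\gamma$ from Proposition \ref{isolated}, take the exponent $m$ associated with $U$ in the definition of cut-offs, and put $a=\gamma/(2m)$. Let $x$ be typical.

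Suppose that \eqref{close} fails for some large $N$. Choose rational numbers
$$r\in\big[\tfrac14e^{-aN},\tfrac13e^{-aN}\big],\qquad s\in[e^{-\gamma N},2e^{-\gamma N}],$$
and $p\in X_0$ with $\dist(p,f^Nx)\le r$. Then $\varphi_{p,r}$ marks the time $N$. Moreover $s\le r^m$, so $s\varphi_{p,r}B\in\cF$ for all $B\in\cE$. By Proposition \ref{isolated} this happens for only finitely many $N$. Hence \eqref{close} holds for all large $N$.

In case (b), this contradicts Lemma \ref{cover}(1). In case (a), Lemma \ref{cover}(2) produces a dominated splitting of index $h$, which is again a contradiction.
\end{proof}

\section{Proof of the remaining results}\label{s:rest}

\subsection{Proof of Theorem \ref{two}}
Let $X_n$ be the set of points of least period $n$. If the periodic points do not have full measure, Theorem \ref{main} applies. Otherwise $\mu(X_n)>0$ for infinitely many $n$, since $f$ is not periodic on $\supp\mu$. So it remains to prove the following. The argument uses the classical theory of Krein collisions along positive paths, see \cite{LM}.

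\begin{prop}\label{periodic}
Let $d\ge2$ and let $\BB$ be standard. If $\mu(X_n)>0$ for infinitely many $n$, then $\{L_2>0\}$ is dense in $\BB$.
\end{prop}

\begin{proof}
Let $A\in\BB$. Take a large $n$ with $\mu(X_n)>0$, and a point $x\in X_n$ in the support of $\mu|_{X_n}$. It suffices to find a cocycle close to $A$ whose $n$-th iterate at $x$ has two eigenvalues of modulus greater than $1$, counted with multiplicity. Indeed the same then holds at nearby points of $X_n$, so $L_2>0$.

Put $M(z)=A_z^n(x)$ and $I=[0,2\pi/n]$. We may assume that for every $\theta\in I$ the matrix $M(\theta)$ has at most one eigenvalue of modulus greater than $1$. Such an eigenvalue is real.

On a thin rectangle above $I$, the eigenvalues of $M(z)$ on $E_z^+(x)$ are holomorphic functions $\lambda_1,\dots,\lambda_d$. They extend continuously to $I$, and holomorphically across all but finitely many points of $I$. The other eigenvalues of $M(z)$ are their inverses. By \eqref{mono}, $\ln|\lambda_j|\ge nt$.

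Consider a non-exceptional $\theta\in I$. If $|\lambda_j(\theta)|=1$, the Cauchy--Riemann equations give $\frac d{d\theta}\arg\lambda_j\le-n$. If $|\lambda_j(\theta)|>1$, then $\lambda_j$ is real nearby and this derivative is $0$. The second case occurs for at most one $j$. So $\arg(\lambda_1\lambda_2)$ decreases by at least $2\pi$ along $I$, and we can fix $\theta\in I$ with $\lambda_1(\theta)\lambda_2(\theta)>0$.

We claim that $M(\theta)$ preserves a real isotropic plane on which its eigenvalues are $\lambda_1,\lambda_2$.

If these numbers are real, take a real eigenvector $w$ for $\lambda_1$. Then $\lambda_2$ is an eigenvalue on the quotient $\{u:\omega(u,w)=0\}/\RR w$. The preimage of an eigenline is the required plane.

If they are not real, then $|\lambda_1|=1$ and $\lambda_2=\bar\lambda_1$. Limits of unit eigenvectors in $E_z^+(x)$ give eigenvectors $v_1,v_2$ for $\lambda_1,\lambda_2$ with $Q(v_j)\ge0$. The $\lambda_1$-eigenspace contains $v_1$ and $\bar v_2$, and $Q(v_1)\ge0\ge Q(\bar v_2)$. So it contains some $w\neq0$ with $Q(w)=0$. Then $\Re w$ and $\Im w$ span the required plane.

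Let $B\in\g$ act as the identity on this plane. Since $\bb$ is dense in $C(X,\g)$, its elements take arbitrary values on a finite set. Choose $b\in\bb$ equal to $B$ at $f^{n-1}x$ and to $0$ on the rest of the orbit. The $n$-th iterate of $e^{sb}A_\theta$ at $x$ is $e^{sB}M(\theta)$, which has the eigenvalues $e^s\lambda_1$ and $e^s\lambda_2$. Taking $s>0$ small finishes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{three}}
The idea is to cancel the differences between the rotation angles by permuting the coordinates, as in a spin echo \cite{H}.

Identify $U(d)$ with $Sp(2d,\RR)\cap O(2d)$. Let $\phi_j=3^{-j}$ and $D=\diag(e^{i\phi_1},\dots,e^{i\phi_d})$, and let $T\in U(d)$ permute the coordinates cyclically. Let $X$ carry the metric $2^{-\min\{|i|:\,x_i\ne x_i'\}}$. Define $A(x)=D$ if $x_0=0$, and $A(x)=T$ if $x_0=1$. Let $\mu_n$ be the invariant probability on the periodic orbit given by the word
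$$0^{n+1}1\,(0^n1)^{d-1},$$
and put $\mu=\sum_{n\ge1}2^{-n}\mu_n$. The periods are unbounded, so $f$ is not periodic on $\supp\mu$.

As a real matrix, $e^{i\phi}D$ has the eigenvalues $e^{\pm i(\phi+\phi_j)}$. Two of them coincide only if $2\phi+\phi_j+\phi_l\in2\pi\ZZ$. For given $\phi$ this happens for at most one pair $j\le l$. So at least $2d-4$ eigenvalues are simple. The spectrum of a real symplectic matrix is invariant under $\lambda\mapsto1/\bar\lambda$, so a simple eigenvalue on the unit circle stays on it under small perturbations. Hence the compact set $\mathcal C=\{e^{i\phi}D:\phi\in\RR\}$ has a neighborhood $\mathcal O$ in $Sp(2d,\RR)$ whose elements have at most two eigenvalues of modulus greater than $1$.

Let $\tilde A$ be $\e$-close to $A$ in $C^\alpha$, and let $\mathbf 0$ be the constant sequence. The $2d$ eigenvalues of $D$ are simple. So after conjugating $\tilde A$ by a constant symplectic matrix $I+O(\e)$, we may assume that $\tilde D=\tilde A(\mathbf 0)$ is a diagonal element of $U(d)$. Let $A'$ be the locally constant cocycle with values $\tilde D$ and $T$.

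If $x_0=1$, then $\norm{\tilde A(x)-A'(x)}=O(\e)$. If $x_0=0$ and the nearest symbol $1$ is at distance $i$, then $\norm{\tilde A(x)-A'(x)}=O(\e2^{-\alpha i})$. Each of our periodic words contains the symbol $1$ exactly $d$ times. So these errors have sum $O(\e)$ over a period, uniformly in $n$. Since $A'$ is orthogonal, the product of $\tilde A$ over a period is $O(\e)$-close to that of $A'$, which equals
$$(T\tilde D^n)^d\tilde D=({\det}_\CC\tilde D)^n\,\tilde D .$$
This matrix is $O(\e)$-close to $\mathcal C$. Thus for small $\e$ all the period products of $\tilde A$ lie in $\mathcal O$. The third exponent of $\tilde A$ then vanishes for every $\mu_n$, and hence for $\mu$. \qed

\begin{rema}
The coding map from the shift to a linear horseshoe of a diffeomorphism of $S^2$ is H\"older, and $A$ extends to a smooth cocycle on $S^2$. So Theorem \ref{three} also gives a $C^1$-open set of cocycles with $L_3=0$ over a smooth diffeomorphism. In particular it gives such open sets in the $C^\infty$ and analytic classes.
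\end{rema}

\end{document}
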